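\documentclass[11pt,reqno,oneside]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\id}{\operatorname{id}}

\title[Rigidity theorems for convex hypersurfaces]{Rigidity Theorems for Noncompact Convex Hypersurfaces in Dimension at Least Four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which complete convex hypersurfaces of $\R^n$, $n\ge4$, are rigid, with no assumption of smoothness, strict convexity or compactness. We prove that an intrinsic isometry between two such hypersurfaces either extends to an isometry of $\R^n$, or is the product of the identity of $\R^{n-3}$ with an intrinsic isometry between convex surfaces in $\R^3$. Consequently, the only nonrigid examples are the cylinders over convex surfaces of total curvature less than $2\pi$. We also prove a sharp local theorem: in Euclidean, spherical or hyperbolic $n$-space, an intrinsic isometry of convex hypersurfaces is a congruence near every point whose face has dimension at most $n-4$. These results contain the theorems of Sen'kin and Borisenko on compact hypersurfaces and on points of strict convexity. The proofs lower the dimension by a version of the Pogorelov map, until Pogorelov's theorem on closed convex surfaces in $\R^3$ applies.
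\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

Let $M^n$ be one of the spaces $\R^n$, $\Sp^n$, $\Hy^n$. A \emph{convex body} is a closed convex set $K\subsetneq M^n$ with nonempty interior; it need not be compact. In $\Sp^n$, convexity means that the cone over $K$ is convex. A \emph{convex hypersurface} is a connected open subset of the boundary $\partial K$ of a convex body, and it is \emph{complete} if it is all of $\partial K$. Each point $p\in\partial K$ lies in the relative interior of a unique face of $K$, the \emph{face of $K$ at $p$}. An \emph{intrinsic isometry} between open subsets of the boundaries of two convex bodies is a homeomorphism that preserves the lengths of all curves. It is a \emph{congruence} if it is the restriction of an isometry of $M^n$. A complete convex hypersurface is \emph{rigid} if every intrinsic isometry from it onto a complete convex hypersurface is a congruence.

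The problem of unique determination of convex hypersurfaces has a global part and a local part.

\begin{problem}\label{prob}
Which complete convex hypersurfaces of $\R^n$ are rigid? Near which points of a convex hypersurface must every intrinsic isometry be a congruence?
\end{problem}

For $n=3$ the global question was answered by Olovianishnikov and Pogorelov. For $n\ge4$ and arbitrary convex hypersurfaces, the earlier results known to us concern compact hypersurfaces and points of strict convexity; see Section~\ref{sec:background}. Our first theorem settles the global question by reducing it to dimension three.

\begin{theorem}\label{thm:global}
Let $n\ge4$, and let $F:\partial K\to\partial L$ be an intrinsic isometry between complete convex hypersurfaces of $\R^n$. If $F$ is not a congruence, then after moving $K$ and $L$ by isometries of $\R^n$ we have
\[
K=K_0\times\R^{n-3},\qquad L=L_0\times\R^{n-3},\qquad F=F_0\times\id,
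\]
where $F_0:\partial K_0\to\partial L_0$ is an intrinsic isometry between complete convex surfaces in $\R^3$. In particular, $\partial K$ is rigid whenever $K$ contains no affine subspace of dimension $n-3$.
\end{theorem}

\begin{theorem}\label{thm:local}
Let $n\ge4$, let $K,L$ be convex bodies in $M^n$, and let $F$ be an intrinsic isometry from a neighborhood of $p$ in $\partial K$ onto an open subset of $\partial L$. If the face of $K$ at $p$ has dimension at most $n-4$, then $F$ is a congruence on some neighborhood of $p$.
\end{theorem}

\begin{remark}
Nothing is assumed about the faces of $L$. The bound $n-4$ is optimal in each of the three geometries. Indeed, consider a convex polyhedral angle with four facets meeting along an $(n-3)$-plane. Its link is a convex spherical quadrilateral. Flexing the quadrilateral gives intrinsic isometries that are not congruences near any point of the $(n-3)$-plane.
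\end{remark}

\subsection{Background and applications}\label{sec:background}

Rigidity of closed convex polyhedra is due to Cauchy and Alexandrov; see \cite{Al}, where unbounded polyhedra and higher dimensions are also discussed. For general closed convex surfaces it is the following theorem \cite{Po}, which is the only rigidity result used in the proofs of Theorems~\ref{thm:global} and~\ref{thm:local}.

\begin{theorem}[Pogorelov]\label{thm:pog}
The boundary of a compact convex body in $\R^3$ is rigid.
\end{theorem}

Noncompact surfaces behave differently. The \emph{total curvature} of a complete convex surface in $\R^3$ is the area of its spherical image. It equals $4\pi$ if the surface is compact and is at most $2\pi$ otherwise. Cylinders have total curvature $0$ and are clearly not rigid. Together with the results of \cite{Ol} and \cite[Chapter III]{Po}, this gives the following statement.

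\begin{theorem}[Olovianishnikov, Pogorelov]\label{thm:op}
A complete noncompact convex surface in $\R^3$ is rigid if and only if its total curvature is $2\pi$.
\end{theorem}

In higher dimensions the smooth theory starts with the Beez--Killing theorem: a hypersurface is locally determined by its metric wherever its second fundamental form has rank at least three. Sacksteder \cite{Sa} proved that a smooth complete convex hypersurface is rigid among smooth hypersurfaces if this rank is attained at one point; see also Dajczer and Gromoll \cite{DG}. These results rest on the Gauss equation. Sen'kin proved the rigidity of compact convex hypersurfaces, and local rigidity at points of strict convexity, in the class $C^1$; see his survey \cite{Se}. Borisenko recently removed the $C^1$ assumption from the compact theorem \cite{B1} and from the local theorem \cite{B2}, in spaces of constant curvature.

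These theorems do not decide the rigidity of a noncompact hypersurface with flat pieces. Its points of strict convexity may form a small and disconnected set, or there may be none. Theorem~\ref{thm:global} completes the classification.

\begin{corollary}\label{cor:class}
For $n\ge4$, a complete convex hypersurface of $\R^n$ fails to be rigid if and only if it is congruent to $\Sigma\times\R^{n-3}$, where $\Sigma\subset\R^3$ is a complete convex surface of total curvature less than $2\pi$.
\end{corollary}

Theorem~\ref{thm:local} is a Beez--Killing theorem for general convex hypersurfaces, in which the codimension of the face in $\partial K$ replaces the rank. It has the following consequence, which needs neither completeness nor, in $\Hy^n$, a condition at infinity.

\begin{corollary}\label{cor:noflat}
Let $n\ge4$, and let $S\subset M^n$ be a convex hypersurface containing no totally geodesic ball of dimension $n-3$. Then every intrinsic isometry of $S$ onto a convex hypersurface of $M^n$ is a congruence.
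\end{corollary}

\subsection{Idea of the proof and organization of the paper}

Write both hypersurfaces locally as graphs, and let $s$ be the sum of the heights of corresponding points. The horizontal projections of a level set of $s$ are two isometric hypersurfaces of $\R^{n-1}$. For cones, this construction is the Pogorelov map of \cite[Chapter V]{Po}. We show that $s$ is a convex function of the horizontal coordinates on either hypersurface, so that the two projections are again convex. The argument adapts the proof of Liberman's lemma on geodesics \cite{Li}. By induction on the dimension the projections are congruent, and by tilting the vertical direction we recover a congruence in $\R^n$.

Near a face of positive dimension the relevant level sets need not close up. For Theorem~\ref{thm:global} we induct on the dimension of the face, and close both level sets by the same wall, placed where $F$ is already known to be a congruence. For Theorem~\ref{thm:local} we prove a statement that is stable under perturbation, and lower the dimensions of the space and of the face together.

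The use of the Pogorelov map for noncompact surfaces was proposed by Pogorelov and taken up in $\R^3$ by Zubkov \cite{Zu}. The technique of closing up its images, by adding points or congruent disks, in order to apply Theorem~\ref{thm:pog} appears in the work of Luo, Luo and Rao \cite{LLR} and of Zhao \cite{Zh} on $\Hy^3$. In the hyperbolic case we view the two hypersurfaces from opposite sides, an idea that goes back to Sen'kin and Milka \cite{Mi}. All the properties of these constructions that we need are proved below.

Section~\ref{sec:prelim} sets up the reduction of dimension. Section~\ref{sec:compact} treats compact level sets. Section~\ref{sec:proofs} proves the main theorems and their corollaries.

\section{Preliminaries}\label{sec:prelim}

\subsection{Convex hypersurfaces and regular points}

We write points of $\R^n$ as $x=(x',x_n)$, put $\pi(x)=x'$, and identify $\R^{n-1}$ with $\{x_n=0\}$. The open ball of radius $r$ about the origin is $B_r$. Convergence of convex bodies means Hausdorff convergence of their intersections with all large closed balls. We use the following standard facts; see \cite{Sch} for background.

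\begin{enumerate}
\item[(F1)] The nearest point projection onto a convex body $L$ in $\R^n$ or $\Hy^n$ is $1$-Lipschitz. Hence a curve that avoids $\inte L$ projects to a curve in $\partial L$ that is no longer. This is the Busemann--Feller lemma.

\item[(F2)] Call $x\in\partial K$ a \emph{lower point} if $x+te_n\in\inte K$ for some $t>0$. The lower points form an open subset of $\partial K$, which is the graph of a convex function on an open convex subset of $\R^{n-1}$. Suppose that $K_j\to K$, and let $C$ be a compact set of lower points of $K$. Then for large $j$ all points of $\partial K_j$ in a fixed neighborhood of $C$ are lower points, and near $\pi(C)$ the graphing functions converge uniformly with bounded Lipschitz constants. This applies in particular to small rotations of $K$.

\item[(F3)] If a convex combination, with positive coefficients, of points of a convex set $E$ equals $p$, then these points lie in the face of $E$ at $p$. The tangent cone of a convex body $K$ is constant along the relative interior of any convex subset of $\partial K$.
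\end{enumerate}

By (F2), intrinsic isometries are locally bi-Lipschitz for the ambient distances, with constants controlled by the slopes of the graphs.

A unit vector $\nu$ is a \emph{central normal} of $K$ at $p\in\partial K$ if it lies in the interior of the tangent cone $T$ at $p$ and $\langle\nu,\cdot\rangle\ge0$ on $T$. Central normals exist. Otherwise $\inte T$ is disjoint from the dual cone $T^*$, and there is $a\ne0$ with $\langle a,\cdot\rangle\ge0$ on $T$ and $\langle a,\cdot\rangle\le0$ on $T^*$. Then $a\in T^*$, so $|a|^2\le0$, which is absurd.

Let $F$ be an intrinsic isometry between open subsets of $\partial K$ and $\partial L$. A point $p$ of its domain is \emph{regular} if $F$ is a congruence near $p$, and \emph{singular} otherwise. Recall that a map between subsets of $M^n$ extends to an isometry of $M^n$ exactly when it preserves distances.

\begin{lemma}\label{lem:regular}
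For each regular point $p$ there is a unique isometry $T_p$ of $M^n$ such that $F=T_p$ near $p$ and $T_p(K)$ coincides with $L$ near $F(p)$. The map $p\mapsto T_p$ is constant on every connected set of regular points.
\end{lemma}

\begin{proof}
Let $F=T$ near $p$. Near $F(p)$, the set $T(K)$ coincides with $L$ or with the closure of its complement. In the second case both sides of $\partial L$ are locally convex, so $\partial L$ is locally a hyperplane, and we compose $T$ with the reflection in it. This gives existence. A nontrivial isometry that fixes an open piece of a convex hypersurface is the reflection in a hyperplane containing that piece, and it exchanges the two sides. This gives uniqueness, and hence local constancy.
\end{proof}

Until Section~\ref{sec:curved} we work in $\R^n$. Put
\[
\Delta(x,z)=|x-z|^2-|F(x)-F(z)|^2 .
\]

\begin{lemma}\label{lem:partner}
Let $U_1,U_2$ be nonempty open subsets of the domain of $F$. If $\Delta=0$ on $U_1\times U_2$, then $F$ is a congruence on each of $U_1$ and $U_2$.
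\end{lemma}

\begin{proof}
Let $X$ be a graph parametrization of part of $U_1$, and let $Y=F\circ X$. Both maps are locally Lipschitz. Since $F$ preserves lengths, $|\partial_\xi X|=|\partial_\xi Y|$ almost everywhere for each direction $\xi$. Using a countable dense set of directions, we find a point $x\in U_1$ at which $X$ and $Y$ are differentiable and $dF:=dY\circ dX^{-1}$ is a linear isometry between two hyperplanes. These hyperplanes are parallel to the supporting hyperplanes of $K$ at $x$ and of $L$ at $y=F(x)$. Let $T$ be the isometry of $\R^n$ that takes $x$ to $y$, extends $dF$, and takes the inner normal to the inner normal.

Let $z\in U_2$. Differentiating $\Delta(\cdot,z)=0$ at $x$ gives
\[
\langle z-x,\xi\rangle=\langle F(z)-y,dF(\xi)\rangle
\]
for all tangent vectors $\xi$. So $T(z)-y$ and $F(z)-y$ have the same tangential component. They have the same length, since $\Delta(x,z)=0$, and their normal components are both nonnegative by convexity. Hence $F=T$ on $U_2$. The case of $U_1$ is symmetric.
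\end{proof}

\subsection{Level sets and the Pogorelov map}\label{sec:level}

On the domain of $F$ define
\[
s(x)=x_n+F(x)_n .
\]
Let $V$ be the open set of those $x$ for which $x$ is a lower point of $K$ and $F(x)$ is a lower point of $L$. Put $\Omega=\pi(V)$ and $\Omega'=\pi(F(V))$. Define a locally bi-Lipschitz homeomorphism $G:\Omega\to\Omega'$ and functions $\varphi$ on $\Omega$ and $\psi$ on $\Omega'$ by
\[
G(x')=F(x)',\qquad \varphi(x')=\psi(G(x'))=s(x),\qquad x\in V.
\]
If $x,z\in V$ and $s(x)=s(z)$, then $x_n-z_n=-(F(x)_n-F(z)_n)$, and therefore
\begin{equation}\label{eq:delta}
\Delta(x,z)=|x'-z'|^2-|G(x')-G(z')|^2 .
\end{equation}
The same computation for velocities shows that \emph{$G$ preserves the length of every curve on which $\varphi$ is constant}.

\begin{remark}
Suppose that $K$ and $L$ are cones over spherical convex bodies and $F$ is homogeneous. If $y=F(x)$ and $x_n+y_n>0$, then on the level set $\{s=1\}$ the map $G$ takes $x'/(x_n+y_n)$ to $y'/(x_n+y_n)$. These are the two components of the Pogorelov map.
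\end{remark}

\begin{proposition}\label{prop:convex}
The functions $\varphi$ and $\psi$ are locally convex. In particular, they are convex on every convex subset of their domains.
\end{proposition}

\begin{proof}
By symmetry it suffices to treat $\varphi$. Suppose that $\varphi$ is not convex in any neighborhood of some point of $\Omega$. Then arbitrarily close to that point there is a unit speed segment $x'(t)$, $0\le t\le l$, along which $\varphi$ exceeds the affine function with the same end values by a function $\omega\ge0$, with $\omega\not\equiv0$. Let $x(t)=(x'(t),f(t))$ be the lift of the segment to $V$, and write $F(x(t))=(y'(t),g(t))$. These curves are Lipschitz and have the same speed, so
\[
|\dot y'|^2=1+\dot f^2-\dot g^2\qquad\text{almost everywhere.}
\]

Let $\bar f,\bar g$ be the affine functions with the same end values as $f,g$. The function $\alpha=\bar f-f$ is concave and nonnegative, and $g-\bar g=\alpha+\omega\ge0$. Hence the curve $\beta(t)=(y'(t),\bar g(t))$ lies on or vertically below lower points of $L$. It avoids $\inte L$ and joins $F(x(0))$ to $F(x(l))$. Put $d=|x(l)-x(0)|$. Since $\alpha$ and $\omega$ vanish at both ends,
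\begin{align*}
\int_0^l|\dot\beta|^2\,dt
&=\frac{d^2}{l}+\int_0^l\dot\alpha^2\,dt-\int_0^l(\dot\alpha+\dot\omega)^2\,dt\\
&=\frac{d^2}{l}-2\int_0^l\dot\alpha\,\dot\omega\,dt-\int_0^l\dot\omega^2\,dt .
\end{align*}
As $\dot\alpha$ is nonincreasing, $\int\dot\alpha\dot\omega\,dt=-\int\omega\,d\dot\alpha\ge0$. By the Cauchy--Schwarz inequality, $\beta$ has length less than $d$.

By (F1), the endpoints of $\beta$ are joined by a curve in $\partial L$ of length less than $d$. This curve lies in the range of $F$ if the segment is short enough. Its preimage joins $x(0)$ to $x(l)$ and is shorter than the chord between them, a contradiction.
\end{proof}

\subsection{Deformation of the level sets under rotations}

For $R\in SO(n)$ we may apply the preceding construction to $RK$, $L$ and $F\circ R^{-1}$. This does not change $\Delta$ or the regular points, but it replaces $s$ by
\[
s_R(x)=(Rx)_n+F(x)_n .
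\]

\begin{lemma}\label{lem:tilt}
Let $x\neq z$ be points of $V$ with $s(x)=s(z)$.
\begin{enumerate}
\item[\rm(1)] The function $R\mapsto s_R(x)-s_R(z)$ takes both signs in every neighborhood of the identity.
\item[\rm(2)] Suppose that $\Delta(\tilde x,\tilde z)=0$ whenever $(\tilde x,\tilde z,R)$ is sufficiently close to $(x,z,\id)$ and $s_R(\tilde x)=s_R(\tilde z)$. Then $x$ is regular.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $x'\ne z'$, since $V$ is a graph. Let $R_\theta$ be the rotation through the angle $\theta$ in the plane spanned by $x'-z'$ and $e_n$. Then
\[
s_{R_\theta}(x)-s_{R_\theta}(z)=|x'-z'|\sin\theta+(x_n-z_n)(\cos\theta-1).
\]
This changes sign at $\theta=0$, which proves (1). Fix a small $\theta_0>0$. For all $(\tilde x,\tilde z)$ near $(x,z)$, the intermediate value theorem gives $\theta\in[-\theta_0,\theta_0]$ with $s_{R_\theta}(\tilde x)=s_{R_\theta}(\tilde z)$. Thus $\Delta$ vanishes near $(x,z)$, and (2) follows from Lemma~\ref{lem:partner}.
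\end{proof}

\section{The case of compact level sets}\label{sec:compact}

In this section $0\in V$ and $F(0)=0$, so that $G(0)=0$ and $\varphi(0)=\psi(0)=0$. We also make the following inductive assumption:
\begin{equation}\tag{$\mathrm C_{n-1}$}\label{eq:C}
\text{the boundary of every compact convex body in $\R^{n-1}$ is rigid.}
\end{equation}
For $n=4$ this is Theorem~\ref{thm:pog}.

\begin{definition}
A \emph{cap} is a triple $(Q,W,c_0)$, where $Q\subset\Omega\cap\Omega'$ is a compact convex body of $\R^{n-1}$ with $0\in\inte Q$, the \emph{wall} $W$ is a closed, possibly empty, subset of $\partial Q$, and $c_0>0$, such that
\begin{enumerate}
\item[(i)] $G$ is the identity on a neighborhood of $W$;
\item[(ii)] $\varphi>c_0$ and $\psi>c_0$ on $\partial Q\setminus W$.
\end{enumerate}
We put $D_c=Q\cap\{\varphi\le c\}$ and $D'_c=Q\cap\{\psi\le c\}$.
\end{definition}

\begin{lemma}\label{lem:cap}
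Let $(Q,W,c_0)$ be a cap, and let $\min_Q\varphi<c\le c_0$. Then $D_c$ and $D'_c$ are compact convex bodies, $G$ restricts to a congruence from $\partial D_c$ onto $\partial D'_c$, and $Q\cap\{\varphi=c\}\subset\partial D_c$.
\end{lemma}

\begin{proof}
The sets are convex by Proposition~\ref{prop:convex}. Let $a\in D_{c_0}$. If $a\in\partial Q$, then $a\in W$ and $G(a)=a$. Otherwise the segment $[0,a]$ lies in $D_{c_0}\cap\inte Q$. Its image under $G$ starts at $0$. This image misses $\partial Q\setminus W$ by (ii), and it misses $W$ because $G$ is injective and fixes $W$ pointwise. So $G(a)\in Q$ in both cases, and $G(D_{c_0})\subset D'_{c_0}$. By symmetry equality holds, and hence $G(D_c)=D'_c$.

These sets have nonempty interior because $c>\min_Q\varphi$, and $G$ maps $\partial D_c$ onto $\partial D'_c$. Near a point of $\partial D_c\cap W$ the map $G$ is the identity. Every other point of $\partial D_c$ lies in $\inte Q$, and near it $\varphi=c$ on $\partial D_c$. Therefore $G:\partial D_c\to\partial D'_c$ is an intrinsic isometry, and by \eqref{eq:C} it is a congruence. Finally, the nonconstant convex function $\varphi|_{D_c}$ cannot attain its maximum at an interior point, which gives the last assertion.
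\end{proof}

\begin{proposition}\label{prop:cap}
If $(Q,\varnothing,c_0)$ is a cap, then $F$ is a congruence on the part of $V$ lying over $Q\cap\{\varphi<c_0\}$.
\end{proposition}

\begin{proof}
Denote this part of $V$ by $U$. It is a graph over an open convex subset of $\R^{n-1}$. By (F2) and compactness, $(Q,\varnothing,c_0)$ is also a cap for $RK$, $L$ and $F\circ R^{-1}$, whenever $R$ is close to the identity.

Let $x\in U$ satisfy $s(x)>\min_Q\varphi$, and choose another point $z\in U$ with $s(z)=s(x)$. Suppose that $(\tilde x,\tilde z,R)$ is close to $(x,z,\id)$ and $s_R(\tilde x)=s_R(\tilde z)$. This common value is in the range of levels allowed by Lemma~\ref{lem:cap} for the rotated pair. That lemma and \eqref{eq:delta} give $\Delta(\tilde x,\tilde z)=0$. By Lemma~\ref{lem:tilt}(2), $x$ is regular.

Thus every singular point of $U$ minimizes $s$ over $Q$. The same argument applies to the rotated pairs. So two singular points $x,z\in U$ satisfy $s_R(x)=s_R(z)$ for all $R$ near the identity, and $x=z$ by Lemma~\ref{lem:tilt}(1). The complement of a point in $U$ is connected and dense. The assertion follows from Lemma~\ref{lem:regular} and the continuity of $F$.
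\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

\subsection{Complete hypersurfaces}

Let $F:\partial K\to\partial L$ be an intrinsic isometry between complete convex hypersurfaces of $\R^n$. A \emph{flat} of $F$ is a convex subset of $\partial K$ on which $F$ preserves distances. Note that $F$ is affine on each flat.

Let $p\in\partial K$, and let $\nu,\nu'$ be inner normals of supporting hyperplanes at $p$ and $F(p)$. Put
\begin{equation}\label{eq:E}
E=\{x\in\partial K:\ \langle\nu,x-p\rangle=0,\ \langle\nu',F(x)-F(p)\rangle=0\}.
\end{equation}

\begin{lemma}\label{lem:flat}
The set $E$ is a closed flat. For each $q\in E$, the face of $E$ at $q$ is the largest flat that contains $q$ in its relative interior.
\end{lemma}

\begin{proof}
Let $x,z\in E$. The segments $[x,z]$ and $[F(x),F(z)]$ lie in $\partial K$ and $\partial L$. Applying $F$ to the first and $F^{-1}$ to the second shows that they have the same length, and that $F$ maps one onto the other. So $E$ is a flat, and it is clearly closed.

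Let $P$ be a flat with $q$ in its relative interior. The two functions in \eqref{eq:E} are affine and nonnegative on $P$, and they vanish at $q$. Hence they vanish on $P$. So $P\subset E$, and by (F3) $P$ lies in the face of $E$ at $q$.
\end{proof}

We write $J(p)$ for the largest flat with $p$ in its relative interior. By the lemma, $J(p)$ is closed, and $\dim J(q)<\dim J(p)$ for every point $q$ of its relative boundary.

\begin{proposition}\label{prop:noline}
Assume \eqref{eq:C}. If no straight line is a flat of $F$, then $F$ is a congruence.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:regular} it suffices to show that every $p\in\partial K$ is regular. We argue by induction on $k=\dim J$, where $J=J(p)$. Assume that $p=F(p)=0$.

\medskip
\textbf{Step 1. Normalization.} We arrange that $e_n$ is a central normal of both $K$ and $L$ at $0$, and that $F$ is the identity on
\[
E=\{x\in\partial K: x_n=F(x)_n=0\}.
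\]

Suppose that $k=0$. Rotate $K$ and $L$ so that $e_n$ is a central normal of both. By Lemma~\ref{lem:flat}, $F|_E$ is the restriction of an orthogonal map fixing $e_n$. Apply the inverse of this map to $L$.

Suppose that $k\ge1$. Since $J$ contains no line, there is a nonzero linear function $\ell$ on its span with compact sublevel sets in $J$. Scale $\ell$ so that $\{\ell=1\}$ meets the relative interior of $J$. Let $\Gamma$ be the part of the relative boundary of $J$ where $\ell\le1$. Radial projection from a relative interior point of $J$ with $\ell=1$ identifies $\Gamma$ with a closed hemisphere, which is a point if $k=1$. Thus $\Gamma$ is compact, connected and nonempty. Its points are regular by induction. By Lemma~\ref{lem:regular}, after moving $L$ we have
\begin{equation}\label{eq:near}
K=L\quad\text{and}\quad F=\id\qquad\text{near }\Gamma .
\end{equation}
As $F$ is affine on flats, it is then the identity on every flat that contains $J$; in particular we still have $F(0)=0$. By (F3) and \eqref{eq:near}, $K$ and $L$ have the same tangent cone along the relative interior of $J$. Rotate both bodies together so that a central normal of this cone becomes $e_n$. The flat $E$ contains $J$, so $F=\id$ on $E$.

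In both cases we may assume that $J$ spans the first factor of $\R^{n-1}=\R^k\times\R^{n-1-k}$. By (F3), the relative interior of $J$ lies in $V$.

\medskip
\textbf{Step 2. The body $Q$ and its wall.} If $k=0$, let $Q$ be a small closed ball about $0$ in $\Omega\cap\Omega'$, and put $W=\varnothing$ and $A=\partial Q$.

If $k\ge1$, choose $\tau<1$ so close to $1$ that \eqref{eq:near} holds near $\tau\Gamma$. Put
\[
C=\tau\,(J\cap\{\ell\le1\}),\qquad A_0=C\cap\{\ell=\tau\}.
\]
The compact convex set $C$ lies in the relative interior of $J$, and its relative boundary is $\tau\Gamma\cup A_0$. For a small closed ball $B$ about $0$ in $\R^{n-1-k}$, put
\[
Q=C\times B,\qquad W=\tau\Gamma\times B,\qquad A=(A_0\times B)\cup(C\times\partial B).
\]
We take $B$ so small that $Q\subset\Omega\cap\Omega'$, and that $F$ is the identity near the part of $V$ over $\overline O$, for some bounded open set $O$ with $W\subset O\subset\overline O\subset\Omega$.

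In both cases $\partial Q=W\cup A$, and $A$ is compact.

\medskip
\textbf{Step 3. Tilting produces a cap.} The convex hull of $E\cap A$ does not contain $0$. Indeed, by (F3) a convex combination equal to $0$ could only involve points of $J\cap A$. This set is empty if $k=0$, and is $A_0\subset\{\ell=\tau\}$ if $k\ge1$. Hence there is $\lambda\in\R^{n-1}$ with $\langle\lambda,\cdot\rangle>0$ on $E\cap A$.

Let $\Sigma$ be the compact set of those $x\in V$ with $x'\in A$ or $F(x)'\in A$. Then $E\cap\Sigma=E\cap A$. Choose a compact neighborhood $\Sigma_1$ of $\Sigma$ in $\partial K$ such that $\langle\lambda,\cdot\rangle>0$ on $E\cap\Sigma_1$. The function $x_n+F(x)_n$ is nonnegative on $\partial K$ and vanishes exactly on $E$, where $F=\id$. By compactness, for all small $\varepsilon>0$ we have
\begin{equation}\label{eq:pos}
\langle u,x+F(x)\rangle>0\quad\text{on }\Sigma_1,\qquad\text{where }u=\frac{e_n+\varepsilon\lambda}{|e_n+\varepsilon\lambda|}.
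\end{equation}

Let $R$ be the smallest rotation with $Ru=e_n$. For the rest of the proof, $G$, $\varphi$ and $\psi$ refer to $RK$, $RL$ and $RFR^{-1}$. The new sum of heights at $Rx$ is $\langle u,x+F(x)\rangle$. If $\varepsilon$ is small, then by (F2) the new domains contain $Q$, the new $G$ is the identity on $O$, and the points of the two new graphs over $A$ come from $\Sigma_1$. By \eqref{eq:pos}, $\varphi$ and $\psi$ are positive on $A$. Thus $(Q,W,c_0)$ is a cap for some $c_0>0$.

\medskip
\textbf{Step 4. Conclusion.} If $k=0$, then $0$ is regular by Proposition~\ref{prop:cap}.

Let $k\ge1$ and take $a\in A_0$, so that $\langle\lambda,a\rangle>0$. The ray from $0$ in the direction $-a$ leaves $C$ at a point $b_0\in\tau\Gamma\subset W$. Fix a point $b$ of the open segment $(0,b_0)$ with $[b,b_0]\subset O$. For small $\varepsilon$ the point $b_1=\pi(Rb)$ lies in $\inte Q$, the segment $[b_1,b_0]$ lies in $O$, and
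\[
\varphi(b_1)=2\langle u,b\rangle<0 .
\]

Let $\varphi(b_1)<c\le c_0$. The segment $[b_1,b_0]$ starts in $\inte D_c$ and ends on $\partial Q$, so it meets $\partial D_c$ at a point of $O$. Near that point $G=\id$ and $D_c=D'_c$. By the uniqueness in Lemma~\ref{lem:regular}, the congruence given by Lemma~\ref{lem:cap} is the identity. Hence $G=\id$ on $Q\cap\{\varphi(b_1)<\varphi\le c_0\}$, which is a neighborhood of $0$.

In the coordinates of Step 1, this says that $F(x)-x$ is parallel to $u$ for all $x$ near $0$. Since $\lambda\ne0$, two different small values of $\varepsilon$ give independent vectors $u$. Therefore $F=\id$ near $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
We use induction on $n$. Statement \eqref{eq:C} is Theorem~\ref{thm:pog} if $n=4$. For $n>4$ it follows from the theorem in dimension $n-1$, since a compact body contains no line. By Proposition~\ref{prop:noline}, if $F$ is not a congruence, then some line is a flat of $F$.

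A closed convex set that contains a line is a cylinder in its direction. So we may assume that $K=K_1\times\R$, that $L=L_1\times\R$, and that $F(0,t)=(0,t)$ for all $t$. The path metrics $d$ of $\partial K$ and $\partial L$ are product metrics, and on either hypersurface
\[
t=\lim_{r\to\infty}\bigl(r-d((x,t),(0,r))\bigr).
\]
Hence $F$ preserves the coordinate $t$. The points $F(x,t)$ and $F(x,0)$ are at distance $|t|$, so they have the same first component. Thus $F=F_1\times\id$, where $F_1:\partial K_1\to\partial L_1$ is an intrinsic isometry in $\R^{n-1}$ that is not a congruence. If $n=4$ this is the assertion. If $n>4$ we apply the induction hypothesis to $F_1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:class}]
The map $F_0\times\id$ is a congruence exactly when $F_0$ is. So the corollary follows from Theorems~\ref{thm:global}, \ref{thm:pog} and~\ref{thm:op}.
\end{proof}

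\subsection{The local theorem in Euclidean space}

From now on \eqref{eq:C} is available for all $n\ge4$. To apply Lemma~\ref{lem:tilt} we need neighborhoods whose size does not depend on the level set. We therefore prove the following stronger form of Theorem~\ref{thm:local}.

\begin{proposition}\label{prop:uniform}
Let $n\ge4$, and let $K_j\to K$ and $L_j\to L$, where all these sets are convex bodies in $\R^n$ with $0$ on their boundaries. Let $F_j$ be intrinsic isometries between open subsets of $\partial K_j$ and $\partial L_j$ with $F_j(0)=0$. Suppose that for some $r>0$ their domains and ranges contain $\partial K_j\cap B_r$ and $\partial L_j\cap B_r$. If the face of $K$ at $0$ has dimension $k\le n-4$, then there is $\delta>0$ such that $F_j$ is a congruence on $\partial K_j\cap B_\delta$ for all large $j$.
\end{proposition}

\begin{proof}
We use induction on $k$, for all $n$ at once. Objects attached to $F_j$ carry the index $j$, and $j$ is always large. By (F2), the maps $F_j$ and $F_j^{-1}$ are uniformly Lipschitz on fixed neighborhoods of $0$. Let $\nu$ be a central normal of $K$ at $0$. Rotate $L$ and the $L_j$ so that $e_n$ is a central normal of $L$ at $0$. Then $y_n\ge0$ on $L$, so
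\begin{equation}\label{eq:low}
F_j(x)_n\ge-o(1)\quad\text{as }j\to\infty,
\end{equation}
uniformly for $x$ near $0$.

\medskip
\textbf{Case 1.} $k=0$. We shall rotate $K$ and the $K_j$ so that a unit vector $u$ close to $\nu$ becomes $e_n$. By (F2) there are a closed ball $Q$ about $0$ in $\R^{n-1}$ and small numbers $0<r_1<r_2$ with the following properties, for all such $u$. First, $Q\subset\Omega_j\cap\Omega'_j$. Second, every $x\in V_j$ with $x'\in\partial Q$ or $F_j(x)'\in\partial Q$ lies in the annulus $N=\{r_1\le|x|\le r_2\}$.

Since $0$ is an extreme point of $K$, it is not in the convex hull of $K\cap N$. Choose $\lambda$ with $\langle\lambda,\cdot\rangle>0$ on $K\cap N$, and let $u$ be the unit vector in the direction $\nu+\varepsilon\lambda$, with $\varepsilon>0$ small. After the rotation, $x_n\ge2c_0$ on $K\cap N$ for some $c_0>0$. By \eqref{eq:low}, $(Q,\varnothing,c_0)$ is a cap for $F_j$. The functions $\varphi_j$ are uniformly Lipschitz and vanish at $0$, so $Q\cap\{\varphi_j<c_0\}$ contains a fixed ball about $0$. Now apply Proposition~\ref{prop:cap}.

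\medskip
\textbf{Case 2.} $k\ge1$. Since $\partial L$ is a Lipschitz graph near $0$, there is $\mu<1$ with $y_n\le\mu|y|$ for $y\in\partial L$ near $0$. Let $e$ be a unit vector parallel to the face of $K$ at $0$. For each $\eta>0$, the vector $e+\eta\nu$ is interior to the tangent cone of $K$. Take $\eta$ small, and rotate $K$ and the $K_j$ so that this vector points in the direction $e_n$. Then $0$ is a lower point of $K$, and $\langle e,e_n\rangle>\mu$. Fix a small closed ball $Q$ about $0$ with $Q\subset\Omega_j\cap\Omega'_j$.

We first show that
\begin{equation}\label{eq:neg}
\limsup_j\,\min_Q\varphi_j<0,\qquad\limsup_j\,\min_Q\psi_j<0 .
\end{equation}
Let $a=-te$, with $t>0$ small. The segment $[0,a]-\nu$ misses $K$, and its nearest point projection onto $K$ is $[0,a]$. Its projection onto $K_j$ is a curve in $\partial K_j$ of length at most $t$, whose endpoints tend to $0$ and $a$. Let $a_j$ be the endpoint near $a$. Then $|F_j(a_j)|\le t+o(1)$, and so
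\[
s_j(a_j)\le-t\langle e,e_n\rangle+\mu t+o(1).
\]
For small $t$ both $a_j$ and $F_j(a_j)$ lie over $Q$. This proves \eqref{eq:neg}.

\medskip
\emph{Claim.} There is $\delta_1>0$ such that $\Delta_j(x,z)=0$ whenever $j>1/\delta_1$, $\|R-\id\|<\delta_1$, and $x,z\in\partial K_j\cap B_{\delta_1}$ satisfy $s_{j,R}(x)=s_{j,R}(z)$.

Suppose not. Along a subsequence there are counterexamples $(x_j,z_j,R_j)\to(0,0,\id)$. Replace $K_j$ by $R_j(K_j-x_j)$ and $L_j$ by $L_j-F_j(x_j)$. The limits $K$ and $L$ do not change, and the hypotheses hold with a smaller $r$, so everything said above remains true. We now have points $z_j\to0$ with $s_j(z_j)=0$ and $\Delta_j(0,z_j)\ne0$.

Pass to a subsequence along which $\varphi_j\to\varphi$ and $\psi_j\to\psi$ uniformly on $Q$. By Proposition~\ref{prop:convex} and \eqref{eq:neg}, the sets
\[
D_j=Q\cap\{\varphi_j\le0\},\qquad D'_j=Q\cap\{\psi_j\le0\}
\]
are convex bodies in $\R^{n-1}$. They converge to the convex bodies $D=Q\cap\{\varphi\le0\}$ and $D'=Q\cap\{\psi\le0\}$. In $\inte Q$, the boundaries of all these bodies are the zero sets of the defining functions. So $G_j$ restricts to an intrinsic isometry between neighborhoods of $0$, of uniform size, in $\partial D_j$ and $\partial D'_j$.

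Let $f$ be the function whose graph is the set of lower points of $K$. By \eqref{eq:low} we have $f\le\varphi$, and hence $f\le0$ on $D$. As $K$ contains a ball centered on the positive $x_n$-axis, it follows that $D\subset K\cap\R^{n-1}$ near $0$. Every short segment of $D$ with midpoint $0$ therefore lies in $\R^{n-1}$ and in the face of $K$ at $0$. Since $e\notin\R^{n-1}$, the face of $D$ at $0$ has dimension at most $k-1\le(n-1)-4$. The induction hypothesis gives $|z_j'|=|G_j(z_j')|$ for large $j$. Then $\Delta_j(0,z_j)=0$ by \eqref{eq:delta}. This contradiction proves the claim.

\medskip
By \eqref{eq:neg} there is a ball $Q_1\subset\inte Q$ about $0$, independent of $j$, on which $\varphi_j>\min_Q\varphi_j$ and over which $V_j$ lies in $B_{\delta_1}$. Let $x\in V_j$ lie over $Q_1$. The level set of $\varphi_j$ through $x'$ is locally a convex hypersurface of $\R^{n-1}$. So there is $z\ne x$ in $V_j\cap B_{\delta_1}$ with $s_j(z)=s_j(x)$. By the claim and Lemma~\ref{lem:tilt}(2), $x$ is regular. By Lemma~\ref{lem:regular}, $F_j$ is a congruence over $Q_1$.
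\end{proof}

\subsection{The spherical and hyperbolic cases}\label{sec:curved}

We need a hyperbolic counterpart of Proposition~\ref{prop:convex}. We use the upper half-space model $\R^n\times(0,\infty)$ of $\Hy^{n+1}$, write its points as $(x',h)$, and again put $\pi(x',h)=x'$. Geodesics are straight lines in the chart $(x',|x'|^2+h^2)$.

Let $\tilde K,\tilde L$ be convex bodies in $\Hy^{n+1}$, and let $\tilde F$ be an intrinsic isometry between neighborhoods of $o=(0,1)$ in their boundaries, with $\tilde F(o)=o$. Suppose that at $o$ the \emph{upward} direction points into $\inte\tilde K$, and the \emph{downward} direction points into $\inte\tilde L$. Near $o$, the body $\tilde K$ is the region above the graph of a function $f$, and $\tilde L$ is the region below the graph of a function $g$. Here
\begin{equation}\label{eq:hc}
|x'|^2+f(x')^2\ \text{ is convex},\qquad |y'|^2+g(y')^2\ \text{ is concave}.
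\end{equation}
Define $G$ and $\sigma$ near $0$ by
\[
\tilde F(x',f(x'))=\bigl(G(x'),g(G(x'))\bigr),\qquad\sigma=\log f-\log(g\circ G).
\]

\begin{lemma}\label{lem:hyp}
If $Q\subset\R^n$ is a small closed ball about $0$, then
\[
D=Q\cap\{\sigma\le0\}\qquad\text{and}\qquad D'=Q\cap\{\sigma\circ G^{-1}\le0\}
\]
are convex. If $\sigma$ vanishes on a segment in $Q$, then the graph of $f$ over it is a geodesic segment.
\end{lemma}

\begin{proof}
Let $x'(t)$, $0\le t\le l$, be a unit speed segment in $Q$ on which $\sigma\ge0$, with $\sigma=0$ at both ends. We show that $\sigma$ vanishes on it, which gives the convexity of $D$. Put $y'(t)=G(x'(t))$, regard $f$ and $g$ as functions of $t$, and put $\rho=g/f\le1$. Equality of hyperbolic speeds gives
\[
|\dot y'|^2=\rho^2(1+\dot f^2)-\dot g^2=\rho^2-2\rho\dot\rho f\dot f-\dot\rho^2f^2 .
\]
By \eqref{eq:hc}, the function $m=t+f\dot f$ is nondecreasing. Integration by parts yields
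\begin{equation}\label{eq:hyp}
\int_0^l(|\dot y'|^2-1)\,dt=\int_0^l(\rho^2-1)\,dm-\int_0^l\dot\rho^2f^2\,dt\le-\int_0^l\dot\rho^2f^2\,dt .
\end{equation}

Let $(x'(t),h(t))$ be the geodesic segment joining the two ends of the graph, and let $d$ be its length. It is an arc of a semicircle, so $h\sqrt{1+\dot h^2}$ is a positive constant $a$. It lies in $\tilde K$, so $h\ge f\ge g$. Hence the curve $\beta(t)=(y'(t),h(t))$ avoids $\inte\tilde L$, and it joins the images of the two ends under $\tilde F$. By the concavity of the square root, its length is
\[
\int_0^l\frac{\sqrt{|\dot y'|^2+\dot h^2}}{h}\,dt\le d+\frac1{2a}\int_0^l(|\dot y'|^2-1)\,dt .
\]
Project $\beta$ onto $\tilde L$ and apply $\tilde F^{-1}$, which is possible if $Q$ is small. We obtain a curve in $\partial\tilde K$ that is no longer than $\beta$ and joins two points at distance $d$. By \eqref{eq:hyp}, $\dot\rho=0$ almost everywhere, so $\sigma=0$ on the segment. Moreover, this curve has length exactly $d$. So the geodesic segment lies in $\partial\tilde K$, and $h=f$. This proves the last assertion as well.

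For $D'$, start with a unit speed segment $y'(t)$ on which $\sigma\circ G^{-1}\ge0$, with equality at the ends, and exchange the roles of the two hypersurfaces. Now $\rho=f/g\ge1$, and $m=t+g\dot g$ is nonincreasing, so again $\int(\rho^2-1)\,dm\le0$. The geodesic segment has height $h\le g\le f$, so the curve $(x'(t),h(t))$ avoids $\inte\tilde K$. The rest of the argument is unchanged.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $k\le n-4$ be the dimension of the face of $K$ at $p$.

\medskip
\textbf{Case 1.} $M^n=\R^n$. Apply Proposition~\ref{prop:uniform} to a constant sequence.

\medskip
\textbf{Case 2.} $M^n=\Sp^n$. The map $tx\mapsto tF(x)$, $t>0$, is an intrinsic isometry between open subsets of the boundaries of the cones over $K$ and $L$ in $\R^{n+1}$. The face of the first cone at $p$ has dimension $k+1\le(n+1)-4$. By Case 1, $F$ preserves chordal distances near $p$, and hence spherical distances.

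\medskip
\textbf{Case 3.} $M^n=\Hy^n$. Write $\Hy^{n+1}=\Hy^n\times\R$, with the metric $\cosh^2t\,g_{\Hy^n}+dt^2$. The sets $\tilde K=K\times\R$ and $\tilde L=L\times\R$ are intersections of half-spaces, hence convex bodies, and $\tilde F=F\times\id$ is an intrinsic isometry. The face $P$ of $\tilde K$ at $(p,0)$ has dimension $k+1$ and contains the geodesic $\gamma=\{p\}\times\R$.

Choose an upper half-space model for $\tilde K$ in which $(p,0)=o$, and the upward direction points into $\inte\tilde K$ and is not orthogonal to $\gamma$. Choose one for $\tilde L$ in which $(F(p),0)=o$, and the downward direction points into $\inte\tilde L$ and is orthogonal to $\tilde F(\gamma)$. Let $Q,D,D'$ be as in Lemma~\ref{lem:hyp}.

Regard $\sigma$ as a function of $(x,t)\in\partial K\times\R$. Its derivative $\partial_t\sigma$ is continuous, and it is nonzero at $(p,0)$ by our choice of models. So near $(p,0)$ the zero set of $\sigma$ is the graph of a continuous function $t=t(x)$, and $\sigma$ changes sign across it. For small $Q$, it follows that $D$ and $D'$ are convex bodies in $\R^n$, whose boundaries in $\inte Q$ are the zero sets of $\sigma$ and $\sigma\circ G^{-1}$. Where $\sigma=0$, corresponding points have equal heights. Hence $G$ restricts to a Euclidean intrinsic isometry between neighborhoods of $0$ in $\partial D$ and $\partial D'$.

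By the last assertion of Lemma~\ref{lem:hyp}, the face of $D$ at $0$ lies, near $0$, in the convex set $\pi(P)$ of dimension $k+1$. It does not contain a neighborhood of $0$ in $\pi(P)$, because $\sigma$ does not vanish identically on $\gamma$ near $o$. So its dimension is at most $k$. By Case 1, $G$ preserves Euclidean distances on $\partial D$ near $0$. Since heights are preserved too, $\tilde F$ preserves the hyperbolic distances between the points $(x,t(x))$, for $x$ near $p$. Finally,
\[
\cosh d\bigl((x,t),(z,t')\bigr)=\cosh t\,\cosh t'\,\cosh d(x,z)-\sinh t\,\sinh t' .
\]
Therefore $d(F(x),F(z))=d(x,z)$ for all $x,z$ near $p$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:noflat}]
The face at each point of $S$ has dimension at most $n-4$. By Theorem~\ref{thm:local} every point is regular, and Lemma~\ref{lem:regular} applies because $S$ is connected.
\end{proof}

\end{document}
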